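\documentclass[11pt]{amsart}
\usepackage{amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newcommand{\Col}{\operatorname{Col}}
\newcommand{\dom}{\operatorname{dom}}
\newcommand{\cf}{\operatorname{cf}}
\newcommand{\tp}{\operatorname{top}}
\newcommand{\pred}{\operatorname{pred}}
\newcommand{\res}{{\upharpoonright}}
\newcommand{\tle}{\trianglelefteq}
\newcommand{\B}{\mathbb B}
\newcommand{\T}{\mathbb T}
\newcommand{\M}{\mathbb M}

\title{The generalized Suslin hypothesis is consistent}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
From an almost huge cardinal we construct a model of ZFC in which there is no $\kappa$-Suslin tree for any regular uncountable cardinal $\kappa$. In this model every successor of a singular cardinal carries a special Aronszajn tree.
\end{abstract}

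\maketitle

\section{Introduction}

For regular uncountable $\kappa$, a \emph{$\kappa$-Suslin tree} is a tree of height $\kappa$ with no chain or antichain of size $\kappa$. The \emph{generalized Suslin hypothesis} (GSH) says that there is no such tree for any $\kappa$. Golshani and Hayut \cite{GH} call its consistency ``an old and major open question in set theory''. We settle this question.

\subsection*{Previous results}
Solovay and Tennenbaum \cite{ST} proved it consistent that there are no $\aleph_1$-Suslin trees. Laver and Shelah \cite{LS} did the same for $\aleph_2$, together with CH. The best global result is that of \cite{GH}: from a proper class of supercompact cardinals, all Aronszajn trees at all successors of \emph{regular} cardinals can be special.

At successors of singular cardinals, to my knowledge, Suslin trees have been eliminated only by obtaining the tree property, as in Magidor and Shelah \cite{MS}. This has been done on bounded segments of such cardinals \cite{GH2,Ad}, and on all regular cardinals from $\aleph_2$ to slightly beyond $\aleph_{\omega^2}$ \cite{Long}. In the other direction, Brodsky and Rinot \cite{BR} showed that singularizing $\nu$ by Prikry, Magidor or Radin forcing adds a $\nu^+$-Suslin tree if $2^\nu=\nu^+$.

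\begin{theorem}\label{main}
Suppose there is an almost huge cardinal. Then a rank initial segment of a forcing extension satisfies $\mathrm{ZFC}+\mathrm{GSH}$. In this model every uncountable limit cardinal is a singular strong limit, and the following hold whenever $\delta$ is zero or a limit ordinal and $n<\omega$.
\begin{enumerate}
\item If $\nu$ is singular, there is a special $\nu^+$-Aronszajn tree and there is no $\nu^+$-Suslin tree.
\item If $\aleph_{\delta+2n}$ is regular, there are $\aleph_{\delta+2n+1}$-Aronszajn trees, and all are special.
\item $\aleph_{\delta+2n+2}$ has the tree property.
\end{enumerate}
\end{theorem}

By Kurepa's correspondence between trees and lines (see \cite{To}), every linearly ordered space in this model has density equal to its cellularity.

Clause (1) appears to be new even for one singular cardinal. It gives $\square^*_\nu$ without $\nu^+$-Suslin trees. Schimmerling \cite{Sch} asked for this together with GCH, which fails in our model. Clause (3) by itself is the subject of \cite{Go}. We do not claim that all Aronszajn trees at successors of singular cardinals are special.

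\subsection*{Method}
Section 2 proves an iteration theorem that allows Laver--Shelah forcings at $\chi^+$ to be interleaved with arbitrary $\chi^+$-directed closed forcings. It builds on the splitting argument of \cite{LS} and the specialization of names in \cite{GH}. Our iterands also add a club in $\chi$ that controls which Prikry stems matter, an idea suggested by D\v zamonja and Shelah \cite{DS}. In Section 3 the theorem yields a coloring principle at $\chi^+$ together with an indestructible strengthening of the tree property at $\chi^{++}$. This uses Baumgartner's sealing of branches \cite{Ba}, and anticipation of closed forcing as in \cite{La,Ab}.

Sections 4 and 5 join these blocks by Radin forcing with interleaved posets, in the tradition of \cite{FW,Cu92}. Section 6 contains the second main argument: the coloring principle prevents Radin forcing from creating a Suslin tree at the successor of a singularized cardinal.

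\subsection*{Conventions}
Posets may be preorders, and $q\le p$ means that $q$ is stronger. We write $p\equiv q$ if $p\le q\le p$. The terms $\mu$-closed and $\mu$-directed closed refer to families of size less than $\mu$. An extension has \emph{$\chi$-covering} if each of its sets of at most $\chi$ ordinals is contained in a ground model set of size $\chi$. Standard facts on iterations, absorption into collapses and lifting embeddings are in \cite{Cu}.

A \emph{tree order} on an ordinal $\mu$ is a transitive relation, contained in the ordinal order, in which the predecessors of each point form a chain. A \emph{branch} always means a downward closed chain that is unbounded in $\mu$. Every unbounded chain generates a branch, and distinct branches have bounded intersection.

\section{An iteration theorem}

In Sections 2 and 3, $\chi=\chi^{<\chi}$ is regular and uncountable, $\lambda>\chi$ is supercompact, and $W$ is the extension of $V$ by $\Col(\chi,{<}\lambda)$. From the generic collapse we read off a function $h(x,y)<\chi$, defined for $x<y<\lambda$, such that each $h(\cdot,y)$ is injective. In this section we work in $W$.

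\subsection{The iteration}
In a forcing extension of $W$, a \emph{tree graph} is a graph on $\lambda$ of the form
\[
\{\{x,y\}:\text{some }b\in\B\text{ forces }x\mathrel{\dot\prec}y\}.
\]
Here $\B\in W$ is, in $W$, a $\chi$-cc poset of size at most $\chi$, and $\dot\prec$ is a $\B$-name, in the extension, for a branchless tree order on $\lambda$. A \emph{task} consists of a set $X\in\{\emptyset,\lambda\}$ and tree graphs $\langle\Gamma_\xi:\xi<\chi\rangle$ such that $\Gamma_\xi=\emptyset$ for every singular limit ordinal $\xi$.

An \emph{approximation} is a pair $(e,f)$, where $e$ is a closed bounded subset of $\chi$ containing $0$, and $f$ is a partial function from $\lambda$ to $\chi$ of size less than $\chi$. Put $(e',f')\le(e,f)$ if $f'\supseteq f$, $e'$ end-extends $e$, and every member of $e'\setminus e$ exceeds $h(x,y)$ for all $x<y$ in $\dom f$. An approximation is \emph{valid} for a task if $\dom f\subseteq X$ and, for $x<y$ in $\dom f$,
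\begin{equation}\label{valid}
f(x)=f(y),\quad \xi\in e,\quad \xi\le h(x,y)
\quad\Longrightarrow\quad \{x,y\}\notin\Gamma_\xi.
\end{equation}
A directed family of fewer than $\chi$ approximations has a greatest lower bound, its \emph{limit}: take unions and close the first coordinate. A point added by closing exceeds all relevant values of $h$, so limits preserve validity.

Consider an iteration $P=P_\gamma$ of the following kind. At even $\alpha$ we are given a $P_\alpha$-name $\dot D_\alpha$ for a $\lambda$-directed closed poset. At odd $\alpha$ we are given a $P_\alpha$-name for a task, with graphs $\dot\Gamma^\alpha_\xi$. A condition is a pair $p=(w^p,t^p)$ as follows.
\begin{itemize}
\item The \emph{working part} $w^p$ assigns approximations in $W$ to fewer than $\chi$ odd ordinals, and $p\res\alpha$ forces that $w^p(\alpha)$ is valid.
\item The \emph{term part} $t^p$ is defined on at most $\chi$ even ordinals, and $t^p(\alpha)$ is a name for a member of $\dot D_\alpha$.
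\end{itemize}
We put $q\le p$ if the domains increase, $w^q\le w^p$ coordinatewise, and $q\res\alpha\Vdash t^q(\alpha)\le t^p(\alpha)$ for $\alpha\in\dom t^p$. Taking limits of working parts and names for lower bounds shows that $P$ is $\chi$-directed closed.

\begin{theorem}\label{iteration}
$P$ has $\chi$-covering. In particular it preserves $\lambda$.
\end{theorem}

Let $\T$ be the set of term parts. Write $t'\tle t$ if $\dom t'\supseteq\dom t$ and the trivial condition forces $t'(\alpha)\le t(\alpha)$ for each $\alpha\in\dom t$. Then $\T$ is $\lambda$-directed closed. Write $q\tle p$ if $w^q\le w^p$ and $t^q\tle t^p$. Strengthening a term part in this order preserves being a condition.

We will often use \emph{mixing}. Suppose $\langle t_i\rangle$ is $\tle$-descending, of length less than $\chi$, and $r\le(\emptyset,t_i)$ for all $i$. Then there is $t$ with $t\tle t_i$ for all $i$ and $(w^r,t)\equiv r$. Indeed, let $t(\alpha)$ name $t^r(\alpha)$ if that is a lower bound of the $t_i(\alpha)$, and some other lower bound otherwise. In particular, every $q\le p$ is equivalent to some $q'\tle p$.

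\subsection{Families of conditions}
Fix a large $H=H(\Omega)$ containing $P$. Let $Z$ be the set of pairs $z=(N_z,t_z)$ such that $t_z\in\T$, $N_z\prec H$, $\chi+1\subseteq N_z$, $|N_z|=\chi$, and $N_z$ is closed under sequences of length less than $\chi$.

Take an $|H|$-supercompactness embedding $j:V\to M$ with critical point $\lambda$, and let
\[
\mathbb S=\T\times\Col(\chi,[\lambda,j(\lambda))).
\]
Write $t(s)$ for the first coordinate of $s\in\mathbb S$. The poset $\mathbb S$ is $\chi$-closed, and by absorption it is equivalent to its second factor. So after forcing with $\mathbb S$, the embedding $j$ lifts to $W$, and the target model contains $j\res H$ and the $\T$-generic $K$. The directed set $j[K]$ has a lower bound $t^*\in j(\T)$. Fix a name for $t^*$ and define in $W$
\[
F_s=\{A\subseteq Z:s\Vdash(j[H],t^*)\in j(A)\}.
\]
The following properties are immediate.
\begin{itemize}
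\item $F_s$ is a proper $\lambda$-complete filter, and it grows as $s$ is strengthened. Every $F_s$-positive set belongs to $F_{s'}$ for some $s'\le s$.
\item $F_s$ is fine and normal. That is, each $x\in H$ lies in almost every $N_z$, and a function with $g(z)\in N_z$ on a positive set is constant on a positive subset.
\item $t_z\tle t(s)$ for almost all $z$.
\end{itemize}
Given $s$ and $s'$, a statement holds for \emph{almost all pairs} if there are $A\in F_s$ and $A'\in F_{s'}$ such that it holds whenever $z\in A$, $z'\in A'$ and $z\in N_{z'}$. For any $g:Z\to H$, normality gives $g(z)\in N_{z'}$ for almost all pairs.

For $\beta\le\gamma$ and a working part $v$ on $[\beta,\gamma)$, let
\[
Q(\beta,v)=\{p\in P:w^p\res[\beta,\gamma)=v\},
\]
with the order of $P$. Term parts are unrestricted here. Note that $P=Q(\gamma,\emptyset)$. Fix $Q=Q(\beta,v)$.

A \emph{family} is a pair $a=(s,\langle p_z:z\in Z\rangle)$, with $s\in\mathbb S$, for which there is a condition $(w,t(s))\in Q$ such that
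\[
p_z\in Q\quad\text{and}\quad p_z\tle(w,t_z)
\qquad\text{for $F_s$-almost all }z.
\]
We call $(w,t(s))$ a \emph{base} of $a$. To \emph{extend} a family is to strengthen $s$ and to $\tle$-strengthen $p_z$ for almost all $z$, in the sense of the new filter. A second family is written $a'=(s',\langle p'_z\rangle)$, and the working parts of $p_z,p'_z$ are written $w_z,w'_z$.

Let $w\res N$ be obtained from $w$ by keeping only the coordinates in $N$ and replacing each $(e,f)$ by $(e,f\res N)$. A family has \emph{root} $u$ if $w_z\res N_z=u$ for almost all $z$. Since $w_z\res N_z\in N_z$, every family has an extension with a root.

A \emph{matched triple} $(a,a',\rho)$ consists of two families with the same root and a condition $\rho\in Q$ that is equivalent to a base of each. Matched triples are ordered coordinatewise.

\begin{lemma}\label{limits}
A descending sequence of fewer than $\chi$ matched triples has a matched lower bound whose working parts are the limits of the given working parts.
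\end{lemma}

\begin{proof}
Take a lower bound $\rho$ of the $\rho_i$ with the limit working part. By mixing, choose lower bounds $s$ of the $s_i$ and $s'$ of the $s'_i$ with
\[
(w^\rho,t(s))\equiv\rho\equiv(w^\rho,t(s')).
\]
On each side, for almost all $z$, take the limit of the working parts and a $\tle$-lower bound of the term parts. Restriction to $N_z$ commutes with limits, so the roots agree.
\end{proof}

Consider a matched triple with root $u$, and let $\alpha\in\dom u$. For almost all pairs we can write $w_z(\alpha)=(e,f_z)$ and $w'_{z'}(\alpha)=(e,f'_{z'})$, where $e$ is the first coordinate of $u(\alpha)$. The triple is \emph{separated at $\alpha$} if, for almost all pairs, every common extension of $p_z\res\alpha$ and $p'_{z'}\res\alpha$ forces that no $\dot\Gamma^\alpha_\xi$ with $\xi\in e$ has an edge between $\dom f_z\setminus N_z$ and $\dom f'_{z'}\setminus N_{z'}$. It is \emph{$\zeta$-tall at $\alpha$} if $\max e>\zeta$.

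We prove the following statement by induction on $\beta\le\gamma$.
\begin{quote}
$S(\beta)$: For every $v$ and $\zeta<\chi$, every matched triple for $Q(\beta,v)$ has a matched extension that is separated and $\zeta$-tall at every $\alpha<\beta$ in the domain of its root.
\end{quote}

\subsection{Consequences of $S(\beta)$}
Call $a,a'$ \emph{linked} if for all $A\in F_s$ and $A'\in F_{s'}$ there are $z\in A$ and $z'\in A'$ with $z\in N_{z'}$ such that $p_z,p'_{z'}$ are compatible in $Q$.

Call $r\in Q$ a \emph{residue} of $a$ if every extension of $r$ in $Q$ is compatible in $Q$ with $p_z$ for positively many $z$. Extensions of residues are residues. If $r$ is a residue, we can \emph{extend $a$ below $r$}, meaning that almost all conditions of the extended family are below $r$.

\begin{lemma}\label{conseq}
Assume $S(\beta)$, and let $Q=Q(\beta,v)$.
\begin{enumerate}
\item[(a)] The families in a matched triple are linked.
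\item[(b)] For every family and every dense open $D\subseteq Q$, the set $D\cap N_z$ is predense below $p_z$ for almost all $z$. Hence $Q$ has $\chi$-covering.
\item[(c)] Almost every condition of a family is a residue of it. Hence linked families have a common residue.
\item[(d)] If $r$ is a common residue of $a,a'$, then they extend below $r$ to the families of a matched triple. Its third coordinate can be taken below any prescribed base of $a$.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) By $S(\beta)$ we may assume that the triple is separated at all root coordinates below $\beta$. Shrink $A,A'$ so that they witness all the relevant ``almost all'' statements, and fix $z\in A$. Since $p_z\le\rho\le(\emptyset,t(s'))$, mixing gives $t\tle t(s')$ with $(w_z,t)\equiv p_z$. Replace the first coordinate of $s'$ by $t$. The resulting filter provides $z'\in A'$ with $z,p_z\in N_{z'}$ and $t_{z'}\tle t$.

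The domains of $w_z$ and $w'_{z'}$ meet exactly in the domain of the root. There the sets $e$ agree and the functions $f$ are compatible. Let $w$ be their coordinatewise union, and let $q=(w,t^{p'_{z'}})$. By induction on $\alpha$, $q\res\alpha$ is a condition below both $(w_z,t)\res\alpha$ and $p'_{z'}\res\alpha$. The only new instances of \eqref{valid} are those covered by separation. So $q$ is a common extension in $Q$.

(b) Otherwise, for positively many $z$, choose $q_z\tle p_z$ in $D$ that is incompatible with all members of $D\cap N_z$. Strengthen $s$ so that the $q_z$ form a family with a root. This family is matched with itself. By (a), some $q_z\in N_{z'}$ is compatible with $q_{z'}$, a contradiction.

For covering, take $p\in Q$ and $\chi$ many names for ordinals. Use the family with $t(s)=t^p$ and $p_z=(w^p,t_z)$. By $\lambda$-completeness, almost every $p_z$ forces that each name takes a value decided by a member of $Q\cap N_z$.

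(c) Let $D$ consist of the residues and of those $r$ that are incompatible with $p_z$ for all $z$ in some $A_r\in F_s$. This set is dense and open. For almost all $z$, $D\cap N_z$ is predense below $p_z$, and $z\in A_r$ for every $r\in N_z$ of the second kind. Every extension of such a $p_z$ is compatible with a residue, so $p_z$ is a residue.

(d) Put $r_0=r$, and treat the two families alternately. Given a common residue $r_n$, extend one family below $r_n$ so that it has a root $u_n$. Let $r_{n+1}$ be a typical condition of the extended family. By (c) it is a residue of that family. Since $r_{n+1}\le r_n$, it is a residue of the other one too. Moreover
\[
w^{r_{n+1}}\le u_n\le w^{r_n}
\qquad\text{and}\qquad r_{n+1}\le(\emptyset,t(s_n)),
\]
where $s_n$ belongs to the family just extended. Thus the roots on both sides have the same limit as the $w^{r_n}$. Let $\rho$ be a lower bound of the $r_n$ with this working part, and finish as in Lemma~\ref{limits}. A typical $r_1$ is below the prescribed base.
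\end{proof}

We will use (c) and (d) together as follows. Given a common residue $r$, extend one family below $r$ in any way, and take a residue $r'\le r$ of the result. Then extend the other family below $r'$ in any way. The resulting families have a common residue, so they extend to a matched triple.

\begin{lemma}\label{nobranch}
Assume $S(\alpha)$. Let $G$ be generic for $Q=Q(\alpha,v)$, and let $G_\alpha$ be the induced $P_\alpha$-generic. If $|\B|\le\chi$, then a $\B$-name for a branchless tree order on $\lambda$ over $W[G_\alpha]$ remains such a name over $W[G]$.
\end{lemma}

\begin{proof}
Restriction to $\alpha$ is a projection from $Q$, since $p\res\alpha$ can be replaced by any stronger condition. Lemma~\ref{conseq}(b), applied to $Q(\alpha,\emptyset)$, shows that $P_\alpha$ has $\chi$-covering.

The quotient consists of the $p\in Q$ with $p\res\alpha\in G_\alpha$. We order it by putting $p$ below $q$ if $r^\frown p\res[\alpha,\gamma)\le q$ for some $r\le p\res\alpha$ in $G_\alpha$. We check that it is $\lambda$-closed. Suppose $r$ forces that $\langle\dot p_i:i<\eta\rangle$ is descending, where $\eta<\lambda$. By covering, we may assume that $r$ forces the domains of all their term parts into a set $Y\in W$ of at most $\chi$ even ordinals. For $\delta\in Y\setminus\alpha$, let $t(\delta)$ name a lower bound of the $t^{\dot p_i}(\delta)$ if there is one. By induction on $\delta\ge\alpha$, $(r^\frown(v,t))\res\delta$ is a condition, and
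\[
(r'^\frown(v,t))\res\delta\le p\res\delta
\]
whenever $r'\le r,p\res\alpha$ forces $\dot p_i=p$. Indeed, the induction hypothesis forces every $\dot p_i\res\delta$ into the generic filter. So $v(\delta)$ is valid at odd $\delta$, and the terms descend at even $\delta$.

Now suppose there is a branch in a $\B$-extension of $W[G]$. Some $b\in\B$ forces unboundedly many nodes into it. Thus the tree order $\{(x,y):b\Vdash x\mathrel{\dot\prec}y\}\in W[G_\alpha]$ has a branch in $W[G]$. A descending $\lambda$-sequence in the quotient, deciding larger and larger members of that branch, gives an unbounded chain in $W[G_\alpha]$. This is a contradiction.
\end{proof}

\begin{lemma}[Separation]\label{separation}
Assume $S(\alpha)$, and let $Q=Q(\alpha,v)$. Let $\dot\Gamma$ be a $P_\alpha$-name for a tree graph, and let $x_z,y_z\in\lambda\setminus N_z$ for $z\in Z$. Every matched triple has a matched extension in which, for almost all pairs, every common extension of $p_z\res\alpha$ and $p'_{z'}\res\alpha$ forces $\{x_z,y_{z'}\}\notin\dot\Gamma$.
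\end{lemma}

\begin{proof}
First extend both families below a common residue that decides the poset $\B\in W$ defining $\dot\Gamma$. Let $\prec$ denote the tree order. For almost all pairs we have $x_z\in N_{z'}$, so $x_z<y_{z'}$ as ordinals. Say that $b\in\B$ is \emph{settled} if, for almost all pairs, $(q,b)\Vdash x_z\not\prec y_{z'}$ for every common extension $q$ of $p_z\res\alpha$ and $p'_{z'}\res\alpha$. This persists when the triple is extended.

We claim that, given $b$, some matched extension settles some $b'\le b$. Take a common residue $r$. In an extension by $Q\times\B$ below $(r,b)$, with $Q$-generic $G$, put
\[
c=\{x<\lambda:\exists A\in F_s\ \forall z\in A\ (p_z\in G\Rightarrow x\prec x_z)\}.
\]
Since $r$ is a residue, $\{z:p_z\in G\}$ meets every member of $F_s$. So $c$ is a chain, and it is bounded by Lemma~\ref{nobranch}. Choose $(r_1,b_1)\le(r,b)$ forcing $c\subseteq\eta$, where $\eta<\lambda$. Extend $a'$ below $r_1$.

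Suppose first that, for almost all $z'$, $(p'_{z'},b_1)$ forces that $y_{z'}$ has no predecessor in $N_{z'}\setminus\eta$. Then $(p'_{z'}\res\alpha,b_1)$ forces this too. Since $x_z\in N_{z'}\setminus\eta$ for almost all pairs, $b_1$ is settled.

Otherwise, by normality and $|\B|\le\chi$, we can extend $a'$ and find fixed $x\ge\eta$ and $b_2\le b_1$ such that
\[
(p'_{z'},b_2)\Vdash x\prec y_{z'}\qquad\text{for almost all }z'.
\]
Take a residue $r_2\le r_1$ of the new $a'$. As $(r_2,b_2)\Vdash x\notin c$, we can extend $a$ below $r_2$ and find a fixed $b_3\le b_2$ such that
\[
(p_z,b_3)\Vdash x\not\prec x_z\qquad\text{for almost all }z.
\]
Again the restrictions to $\alpha$ force the same statements. Almost always $x<x_z$, and then $x_z\prec y_{z'}$ would imply $x\prec x_z$. So $b_3$ is settled. In both cases the families have a common residue, and Lemma~\ref{conseq}(d) proves the claim.

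Apply the claim repeatedly, each time starting from a condition incompatible with those settled in earlier steps. Use Lemma~\ref{limits} at limits. Since $\B$ is $\chi$-cc in $W$, after fewer than $\chi$ steps we have settled a maximal antichain.
\end{proof}

\subsection{The induction}
$S(0)$ is trivial. Assume $S(\beta')$ for all $\beta'<\beta$. Fix $\zeta<\chi$ and a matched triple $(a,a',\rho)$ for $Q(\beta,v)$, with root $u$.

For $\beta'<\beta$, put $v'=w^\rho\res[\beta',\gamma)$. \emph{Truncate} the triple by replacing $w_z\res[\beta',\gamma)$ and $w'_z\res[\beta',\gamma)$ by $v'$. The results are conditions, because they still lie $\tle$-below the bases. So we get a matched triple for $Q(\beta',v')$, with the same $\rho$. Given a matched extension of the truncated triple, we can \emph{restore} the original working parts on $[\beta',\gamma)$. This gives a matched extension of the original triple. By $S(\beta')$ we conclude:
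\begin{quote}
$(*)$ Any matched triple can be made separated and as tall as we wish at all root coordinates below $\beta'$, without changing working parts on $[\beta',\gamma)$.
\end{quote}
If $\dom u\cap\beta\subseteq\beta'$ for some $\beta'<\beta$, we are done. Two cases remain.

\emph{Case 1: $\beta$ is a limit of cofinality $\eta<\chi$.} Apply $(*)$ successively along an increasing cofinal sequence of length $\eta$, with tallness $\max(\zeta,\eta)$. Take limits at limit stages and at the end. Let $\alpha<\beta$ be a root coordinate of the final triple. At all sufficiently late successor stages the triple was separated and tall at $\alpha$. This gives the required separation for every $\xi$ in the final set $e$, except possibly for a point added by the last closure. Such a point has cofinality at most $\eta$ and is greater than $\eta$. It is therefore singular, and its graph is empty.

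\emph{Case 2: $\beta=\alpha+1$ and $\alpha\in\dom u$.} Write $w_z(\alpha)=(e,f_z)$ and $w'_z(\alpha)=(e,f'_z)$, and truncate at $\alpha$. Use $\lambda$-completeness and the remark after Lemma~\ref{conseq} to pass to a matched extension with the following property. A single $\varepsilon<\chi$, greater than $\zeta$ and $\max e$, almost always exceeds $|f_z|$, $|f'_z|$, and all values of $h$ on pairs from $\dom f_z$ or from $\dom f'_z$.

List $\dom f_z\setminus N_z$ as $\langle x^i_z:i<\varepsilon\rangle$ and $\dom f'_z\setminus N_z$ as $\langle y^k_z:k<\varepsilon\rangle$, padding with members of $\lambda\setminus N_z$. Apply Lemma~\ref{separation} to $x^i_z$, $y^k_z$ and $\dot\Gamma^\alpha_\xi$ for all $i,k<\varepsilon$ and $\xi\in e\cup\{\varepsilon\}$. This takes fewer than $\chi$ steps. Then apply $S(\alpha)$. Finally restore coordinate $\alpha$, with $e\cup\{\varepsilon\}$ in place of $e$. The choice of $\varepsilon$ makes this a valid extension, and it is separated and $\zeta$-tall as required.

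This proves $S(\beta)$ for all $\beta\le\gamma$. Theorem~\ref{iteration} follows from Lemma~\ref{conseq}(b). \qed

\section{A block of two cardinals}

Let $\theta>\lambda$ be inaccessible. Call $\ell:\theta\to\theta$ \emph{fast} if each $\ell(\alpha)$ is a strong limit cardinal greater than $\lambda$ and $\sup_{\beta<\alpha}\ell(\beta)$. Given a fast $\ell$, define an iteration $P_\theta$ as in Section 2. At even $\alpha$, consider all pairs $(D,\dot\tau)\in H(\ell(\alpha))^{W[G_\alpha]}$ such that $D$ is $\lambda$-directed closed and $\dot\tau$ is a $D$-name for a task. Force with the lottery sum of the posets $D$, indexed by these pairs. At $\alpha+1$ use the task that was chosen. Put
\[
\M(\chi,\lambda,\theta,\ell)=\Col(\chi,{<}\lambda)*\dot P_\theta.
\]
This poset is $\chi$-directed closed and has size $\theta$. It is $\theta$-cc by the $\Delta$-system lemma, and it preserves $\lambda$ by Theorem~\ref{iteration}. A task with $X=\emptyset$ gives an atomless forcing of size $\chi$ that adds a subset of $\chi$. By density, $\M$ forces
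\[
\lambda=\chi^+,\qquad \theta=\chi^{++}=2^\chi=2^\lambda.
\]

\begin{theorem}\label{block}
If $\theta$ is measurable, then $\M(\chi,\lambda,\theta,\ell)$ forces the following.
\begin{enumerate}
\item[(A)] Let $\langle\Gamma_\xi:\xi<\chi\rangle$ be tree graphs, empty at singular limit $\xi$. There are $f:\lambda\to\chi$ and a club $E\subseteq\chi$ containing $0$ such that $\{x,y\}\notin\Gamma_\xi$ whenever $x<y$, $f(x)=f(y)$, $\xi\in E$ and $\xi\le h(x,y)$.
\item[(B)] Every tree order on $\lambda$ has at most $\lambda$ branches.
\item[(C)] Let $\langle<_i:i<\chi\rangle$ be tree orders on $\theta$. There are sets $\mathcal B_i$, each consisting of at most $\chi$ branches of $<_i$, and a stationary set $S\subseteq\theta$ of ordinals of cofinality $\lambda$, with the following property. For $\delta\in S$ and $i<\chi$, the set $\pred_i(\delta)=\{x:x<_i\delta\}$ is either bounded in $\delta$ or equal to $b\cap\delta$ for some $b\in\mathcal B_i$.
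\end{enumerate}
If $\theta$ is supercompact, then $\ell$ can be chosen so that {\rm(C)} also holds after any further $\theta$-directed closed forcing.
\end{theorem}

\begin{proof}
(A) The task is coded by a subset of $\lambda$, so it appears at a bounded stage. It is a task at all later stages, since being branchless is downward absolute. By density it is eventually chosen. The generic approximations give $f$ and $E$: any node can be given an unused color, and any sufficiently large ordinal can be added to $e$.

\emph{Sealing.} Suppose that the task chosen at an even stage $\alpha$ has $X=\emptyset$. In $W_1=W[G_{\alpha+1}]$, let $\langle<_i:i<\chi\rangle$ be tree orders on a regular $\mu$, where $\lambda\le\mu<\ell(\alpha)$. We describe a choice at $\alpha+2$ which ensures that all their branches in the final model lie in $W_1$ and number at most $\lambda$.

Choose $D=\Col(\lambda,2^\mu)$. A nontrivial forcing of size $\chi$ followed by a $\chi^+$-closed forcing has the $\chi^+$-approximation property \cite[Lemma 13]{Ha}. That is, a set of ordinals is in the ground model if its intersections with all ground model sets of size at most $\chi$ are. So after $D$ all branches still lie in $W_1$. There are now at most $\lambda$ of them, and $|\mu|=\cf\mu=\lambda$.

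Fix $i$, and partition $\mu$ into $\lambda$ consecutive bounded intervals, in order type $\lambda$. Let $Y$ be the set of nodes with no $<_i$-predecessor in their own interval. Every branch meets $Y$ unboundedly, and a chain in $Y$ has size $\lambda$ exactly when it is unbounded. Enumerate the traces of the branches on $Y$ as $b_\eta$, in order type at most $\lambda$. Choose $m_\eta\in b_\eta\setminus\bigcup_{\eta'<\eta}b_{\eta'}$. The tails $b_\eta\setminus m_\eta$ are pairwise disjoint. Let $T_i$ be obtained from $Y$ by removing each tail except for its least point $m_\eta$. Then $T_i$ has no chain of size $\lambda$.

The disjoint sum of the $T_i$ can be copied into a branchless tree order on $\lambda$. Choose the task with $X=\lambda$ whose only nonempty graph is its comparability graph $\Gamma_0$. This task makes each $T_i$ a union of $\chi$ antichains.

Suppose a new branch of $<_i$ appears later, with trace $c$ on $Y$. Given $y\in c$, choose $y'>y$ in $c$ outside the tail containing $y$, if there is such a tail. Either $y'\in T_i$, or $y'$ lies in a tail whose least point belongs to $c\cap T_i$ and is above $y$. So $c\cap T_i$ is a chain of size $\lambda$. This is impossible because $\lambda$ is preserved.

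(B) Every tree order on $\lambda$ appears at a bounded stage, and by density it is later sealed.

(C) If $\theta$ is supercompact, use a Laver function to choose a fast $\ell$ such that, for every $\Omega$, some $\Omega$-supercompactness embedding has $j(\ell)(\theta)>\Omega$. Let $G$ be $P_\theta$-generic, and let $g$ be generic for a $\theta$-directed closed $D\in W[G]$. Take such an embedding with $\Omega$ large, and lift it to $j:W\to N$. If $\theta$ is only measurable, let $D$ be trivial and use a normal ultrapower.

The given tree orders lie in $N_1=N[G][g]$, which has the same subsets of $\theta$ as $W[G][g]$. Force a $j(P_\theta)$-generic $G'$ extending $G$ as follows. At $\theta$ it chooses $D$, with generic $g$, and a task with $X=\emptyset$. At $\theta+2$ it seals the orders $<_i$. Then force with $j(D)$ below a lower bound of $j[g]$, and lift $j$ to $W[G][g]$. The last forcing adds no subsets of $\theta$ to $N[G']$.

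Let $b_i$ be the set of $j(<_i)$-predecessors of $\theta$. If $b_i$ is unbounded in $\theta$, it is a branch of $<_i$, so it lies in $N_1$. By Theorem~\ref{iteration} in $N$, one set of size $\chi$ in $N_1$ contains all these branches. Let $\mathcal B_i$ consist of its members that are branches of $<_i$. In $W[G][g]$, let $S$ be the set of all $\delta$ of cofinality $\lambda$ with the property in (C). Since $j(b)\cap\theta=b$ for $b\subseteq\theta$, and $\theta$ has cofinality $\lambda$ in the target model, we have $\theta\in j(S)$. So $S$ is stationary.
\end{proof}

Using only $\Gamma_0$ in (A) gives the following.
\begin{quote}
(A$'$) If $\B\in W$ is $\chi$-cc and has size at most $\chi$, then $\B$ forces over $W[G]$ that every $\lambda$-Aronszajn tree is special.
\end{quote}
Posets that are $\chi$-cc in $V$ remain so in $W$, since the collapse is $\chi$-closed.

\section{The preparation}

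Let $j_0:V\to M_0$ witness that $\kappa$ is almost huge. Thus $j_0$ has critical point $\kappa$, and $M_0$ is closed under sequences of length less than $j_0(\kappa)$. Then $\kappa$ is supercompact in $V_{j_0(\kappa)}$, so $V_\kappa$ has unboundedly many supercompact cardinals.

Work in $V_\kappa$. Let $I_0$ be the class of Mahlo limits of supercompact cardinals. For $\nu\in I_0$, let $\lambda_\nu<\theta_\nu<\mu_\nu$ be the next three supercompact cardinals. Let $\theta_\omega<\mu_\omega$ be the first two. Define an Easton support iteration with the following stages.
\begin{itemize}
\item At $\omega$, force PFA in the usual way, making $\theta_\omega=\aleph_2$.
\item At $\nu\in I_0$, force with $\M(\nu,\lambda_\nu,\theta_\nu,\ell)$, where $\ell$ makes (C) indestructible.
\item In both cases, follow this by a $\theta_\nu$-directed closed Laver preparation of size $\mu_\nu$. It makes the supercompactness of $\mu_\nu$ indestructible under $\mu_\nu$-directed closed forcing \cite{La}.
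\end{itemize}
We have $\kappa\in j_0(I_0)$. Let $V^*$ be the extension of $V$ by this iteration followed by stage $\kappa$ of its $j_0$-image.

In $V^*$ we have $2^\nu=2^{\nu^+}=\nu^{++}=\theta_\nu$ for $\nu\in I_0\cup\{\omega,\kappa\}$. For $\nu<\kappa$, $\mu_\nu$ is supercompact in $V^*_\kappa$.

Moreover, $\kappa$ is $2^\kappa$-supercompact in $V^*$, by Silver's argument. Stage $\kappa$ is $\kappa$-directed closed and has size less than $j_0(\kappa)$, so the image of its generic has a master condition. Hence $j_0$ lifts to $V^*$ after forcing with the rest of the image iteration. That forcing is $\mu_\kappa^+$-closed in $V^*$, so the derived normal measure on $P_\kappa(\theta_\kappa)$ lies in $V^*$. Fix its ultrapower $j:V^*\to M$. Let $I$ be the set of members of $I_0$ that are measurable in $V^*$. Then $\kappa\in j(I)$.

For $\nu\in I\cup\{\omega\}$ and $\eta\in I\cup\{\kappa\}$ above $\nu$, define in $V^*$
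\[
\mathbb Q(\nu,\eta)=\M(\theta_\nu,\mu_\nu,\eta,\ell),
\]
where $\ell$ is the pointwise least fast function. This poset is $\nu^{++}$-directed closed and $\eta$-cc. We use names of least rank. We also attach to each condition an ordinal below $\eta$ bounding the stages it involves, and require that this ordinal not decrease under extension. Then $\mathbb Q(\nu,\eta)=\mathbb Q(\nu,\kappa)\cap V^*_\eta$, and this set is closed under weakening of conditions.

\begin{lemma}\label{prepared}
Let $\nu\in I\cup\{\omega\}$ and $\nu<\eta\in I$. The following hold in the extension of $V^*$ by $\mathbb Q(\nu,\eta)$, where $\eta=\nu^{+4}$.
\begin{enumerate}
\item[(a)] {\rm(A)--(C)} hold for $\chi=\nu^{++}$. In {\rm(A)} we may use any $\chi$-cc poset in $V^*$ of size at most $\chi$.
\item[(b)] If $\nu\in I$, then {\rm(A)--(C)} hold for $\chi=\nu$. In {\rm(A)} we may use any $\nu$-cc poset definable with parameters over $(V^*_\nu,\in,I_0\cap\nu)$.
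\item[(c)] If $\nu=\omega$, all $\aleph_1$-Aronszajn trees are special and $\aleph_2$ has the tree property.
\end{enumerate}
\end{lemma}

\begin{proof}
For (a), apply Theorem~\ref{block} in $V^*_\kappa$.

For (b), everything after the block at $\nu$, including $\mathbb Q(\nu,\eta)$, is $\theta_\nu$-directed closed. It preserves (A) and (B) because it adds no subsets of $\nu^+$. It preserves (C) by the choice of $\ell$; stages beyond $\eta$ add no relevant sets. The posets mentioned belong to the model just before stage $\nu$, since that model contains $V^*_\nu$.

For (c), PFA is preserved by $\omega_2$-closed forcing \cite{KY}, and it implies both statements \cite{Ba}.
\end{proof}

\section{Radin forcing with interleaved blocks}

We now work in $V^*$ and write $V_\nu$ for $V^*_\nu$. The arguments in this section adapt the usual ones for Radin forcing \cite{Gi}.

\subsection{Measure sequences}
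We define measure sequences on $\nu\in I\cup\{\kappa\}$ by recursion. A measure sequence has the form $u=(\nu,\langle U_i:i<\operatorname{lh}u\rangle)$, and we write $\kappa_u=\nu$. It is \emph{short} if $\operatorname{lh}u<\nu^+$.

Let $X_\nu$ be the set of pairs $(v,q)$ such that $v$ is a short measure sequence, $\kappa_v<\nu$ and $q\in\mathbb Q(\kappa_v,\nu)$. A subset of $X_\nu$ is \emph{open} if it is closed under strengthening $q$. For open $A$, let $A^\perp$ be the set of $(v,q)$ such that $(v,q')\notin A$ for all $q'\le q$.

A \emph{measure} is a proper filter $U$ of open subsets of $X_\nu$ with these properties.
\begin{itemize}
\item For every open $A$, either $A\in U$ or $A^\perp\in U$.
\item $\{(v,q):\kappa_v>\xi\}\in U$ for each $\xi<\nu$.
\item If $A_x\in U$ for $x\in V_\nu$, then $\{(v,q):\forall x\in V_{\kappa_v}\ (v,q)\in A_x\}\in U$.
\end{itemize}
Such a filter is $\nu$-complete, and it contains $\{(v,q):\kappa_v\in E\}$ for every club $E\subseteq\nu$. If it contains a union of fewer than $\nu$ open sets, it contains one of them.

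Let $F(u)=\bigcap_iU_i$. If $\operatorname{lh}u=0$, let $F(u)$ consist of all open sets, including $\emptyset$. We call $u$ a \emph{measure sequence} if each $U_i$ is a measure and the following hold.
\begin{enumerate}
\item[(M1)] If $B\in F(u\res i)$, then $B\cap V_{\kappa_v}\in F(v)$ for $U_i$-almost all $(v,q)$.
\item[(M2)] If $B\in U_k$ for some $k<i$, then $B\cap V_{\kappa_v}$ belongs to a measure of $v$ for $U_i$-almost all $(v,q)$.
\item[(M3)] Let $Y$ be a set of triples $(v,B,q)$ with $(v,q)\in X_\nu$ and $B\in F(v)$, closed under strengthening $q$. If $\{(v,q):\exists B\ (v,B,q)\in Y\}\in U_i$, then some $B\in F(u\res i)$ satisfies $\{(v,q):(v,B\cap V_{\kappa_v},q)\in Y\}\in U_i$.
\end{enumerate}

\begin{lemma}
There is a measure sequence $u^*$ on $\kappa$ of length $\kappa^+$.
\end{lemma}

\begin{proof}
Suppose $u^*\res i$ has been defined, where $i<\kappa^+$. Since $M$ is closed under $2^\kappa$-sequences, $u^*\res i$ belongs to $M$ and is a short measure sequence there. The poset $\mathbb Q(\kappa,j(\kappa))^M$ is $\kappa^{++}$-closed, and there are $\kappa^{++}$ open subsets of $X_\kappa$. So there is a descending sequence $\langle q_\xi:\xi<\kappa^{++}\rangle$ in this poset such that, for every open $A$, some $(u^*\res i,q_\xi)$ lies in $j(A)\cup j(A^\perp)$. Put
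\[
U_i=\{A:\exists\xi\ (u^*\res i,q_\xi)\in j(A)\}.
\]
Any $\kappa$ witnesses $\xi$ are bounded, which gives closure under diagonal intersections. Properties (M1)--(M3) follow from $j(B)\cap V_\kappa=B$. For (M3), use a set $B$ with $(u^*\res i,B,q_\xi)\in j(Y)$.
\end{proof}

\subsection{The forcing}
Let $u$ be a measure sequence, and let $\mu\in I\cup\{\omega\}$ be below $\kappa_u$. A condition in $R(\mu,u)$ is a sequence
\[
p=\langle q_0,(u_1,A_1,q_1),\dots,(u_n,A_n,q_n),(u,A_{n+1})\rangle.
\]
Here $n\ge0$, and $u_1,\dots,u_n$ are short. Putting $u_{n+1}=u$, $\kappa_0=\mu$ and $\kappa_k=\kappa_{u_k}$, we require that the $\kappa_k$ increase, $A_k\in F(u_k)$, and $q_k\in\mathbb Q(\kappa_k,\kappa_{k+1})$.

An extension of $p$ may strengthen the $q_k$, shrink the $A_k$ and insert new triples. A new triple $(v,B,q)$ with $\kappa_{k-1}<\kappa_v<\kappa_k$ must satisfy $(v,q)\in A_k$ and $B\subseteq A_k$, for the original $A_k$. An extension with no new triples is \emph{direct}. The direct extension order is $\mu^{++}$-closed. Below $p$, the forcing factors as a product of cones in $R(\mu,u_k)$ and $R(\kappa_k,u)$. Put $R(u)=R(\omega,u)$.

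We write $p=(s,A)$, where $A=A_{n+1}$ and the \emph{stem} $s$ is everything before $(u,A)$. Put $\tp(s)=\kappa_n$. Conditions with the same stem are compatible, so the forcing is $\kappa_u^+$-cc.

Write $t\sqsubseteq s$ if $\tp(t)=\tp(s)$ and $(t,A)\le(s,A)$; this does not depend on $A$. The \emph{cut} $t|\xi$ is obtained by deleting the triples with $\kappa_v>\xi$. If $t$ is the stem of an extension of $(s,A)$, then
\begin{equation}\label{cut}
t|\tp(s)\sqsubseteq s,\qquad (t|\xi,A)\le(s,A)\quad\text{for }\xi\ge\tp(s).
\end{equation}

We use two elementary operations.

\emph{Insertion.} Suppose $v$ occurs in a condition with the set $B$, and $Y$ belongs to a measure of $v$. By (M1), we can insert a triple $(v',B\cap V_{\kappa_{v'}},q)$ with $(v',q)\in B\cap Y$ immediately before $v$.

\emph{Uniformization.} Given $A_s\in F(u)$ for all stems $s$, let $A$ be their diagonal intersection. Then $(s,A)$ forces everything that $(s,A_s)$ forces. Indeed, removing bounded parts from the sets above $\tp(s)$ turns any extension of $(s,A)$ into an extension of $(s,A_s)$.

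For a $\sqsubseteq$-open set $D$ of stems, define
\begin{align*}
X(s,D)&=\{(v,q):s^\frown(v,B,q)\in D\text{ for some }B\},\\
\partial D&=\{s:X(s,D)\text{ belongs to a measure of }u\}.
\end{align*}
Put $D^0=D$ and $D^{n+1}=D^n\cup\partial D^n$. These sets are $\sqsubseteq$-open. For a statement $\sigma$, let $D_\sigma$ be the set of stems of conditions forcing $\sigma$.

\begin{lemma}\label{radin}
Let $D$ be $\sqsubseteq$-open.
\begin{enumerate}
\item[(a)] There is $A_D\in F(u)$ with the following property. If a member of $D$ is obtained by appending $m$ triples $(v,B,q)$ to $s$, all with $(v,q)\in A_D$, then $s\in D^m$.
\item[(b)] If the conditions with stem in $D$ are dense below $(s,A)$, then $\bigcup_nD^n$ is $\sqsubseteq$-dense below $s$.
\item[(c)] $\partial D_\sigma\subseteq D_\sigma$.
\item[(d)] If $D_\sigma$ is $\sqsubseteq$-dense below $s$, then $s\in D_\sigma$.
\item[(e)] Every condition has a direct extension deciding $\sigma$.
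\end{enumerate}
\end{lemma}

\begin{proof}
(a) For each $s$, intersect the sets $X(s,D^n)^\perp$ over those $n$ with $s\notin\partial D^n$. Let $A_D$ be the diagonal intersection of the results. Now remove the appended triples one at a time, starting with the last.

(b) Given $t\sqsubseteq s$, take an extension of $(t,A\cap A_D)$ with stem in $D$. Cut it at $\tp(s)$ and use (a).

For the remaining parts, fix by uniformization a set $A^0$ such that $(t,A^0)\Vdash\sigma$ for all $t\in D_\sigma$, and likewise for $\neg\sigma$.

(c) Suppose $X(s,D_\sigma)\in U_i$. By (M3) there is $B\in F(u\res i)$ with
\[
Y_1=\{(v,q):s^\frown(v,B\cap V_{\kappa_v},q)\in D_\sigma\}\in U_i.
\]
Let $Y_0=\{(v,q)\in B:B\cap V_{\kappa_v}\in F(v)\}$. Let $Y_2$ be the set of $(v,q)$ such that $Y_1\cap V_{\kappa_v}$ belongs to a measure of $v$. By (M1) and (M2), $A=A^0\cap(Y_0\cup Y_1\cup Y_2)\in F(u)$.

Take any extension of $(s,A)$. Consider its first triple above $\tp(s)$ whose pair $(v,q)$ is outside $Y_0$. If there is none, consider its final entry. Either the pair is in $Y_1$, or we can insert a triple from $Y_1$ immediately before this entry. We now have a triple $(v,B',q)$ with $(v,q)\in Y_1$ such that all triples between $\tp(s)$ and $\kappa_v$ come from $Y_0$. Intersect their sets, and $B'$, with $B$. The result extends $(s^\frown(v,B\cap V_{\kappa_v},q),A^0)$, so it forces $\sigma$. Hence $(s,A)\Vdash\sigma$.

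(d) For $t\sqsubseteq s$ choose $g(t)\sqsubseteq t$ in $D_\sigma$. Let $A$ consist of the $(v,q)\in A^0$ such that $V_{\kappa_v}$ is closed under $g$. In any extension of $(s,A)$ we may replace the cut $t$ at $\tp(s)$ by $g(t)$. The result forces $\sigma$.

(e) We use induction on $\kappa_u$. By (b) and (c), $D=D_\sigma\cup D_{\neg\sigma}$ is $\sqsubseteq$-dense. This suffices if the stem has no triples. Otherwise regard the stem as a pair $(r,q)\in R(\mu,v)\times\mathbb Q(\kappa_v,\kappa_u)$. The first factor is $\kappa_v^+$-cc and the second is $\kappa_v^{++}$-closed. So there are $q'\le q$ and a maximal antichain $J$ below $r$ with $(r',q')\in D$ for all $r'\in J$. By induction, a direct extension $r^*$ of $r$ decides whether the member $r'$ of $J$ in the generic filter has $(r',q')\in D_\sigma$. The stem $(r^*,q')$, with the final set intersected with $A^0$, decides $\sigma$.
\end{proof}

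\begin{lemma}\label{regular}
$R(u^*)$ preserves the regularity of $\kappa$.
\end{lemma}

\begin{proof}
Let $\dot f$ name a function from $\zeta<\kappa$ to $\kappa$. For $\xi<\zeta$, let $D_\xi$ be the set of stems of conditions deciding $\dot f(\xi)$. For $s\in D_\xi$, let $g(s,\xi)$ be the value decided. Given $p=(s_0,A)$, we may assume that $(s,A)$ decides $\dot f(\xi)$ whenever $s\in D_\xi$.

There are only $\kappa$ sets $X(s,D_\xi^n)$. Choose $i<\kappa^+$ such that each of them that lies in a measure of $u^*$ lies in one of index below $i$. By (M2), diagonal intersection and Lemma~\ref{radin}(b), $U_i$-almost every $(v,q)$ has the following properties, for all stems $s\in V_{\kappa_v}$ and all $\xi<\zeta$ and $n<\omega$.
\begin{itemize}
\item Some $t\sqsubseteq s$ lies in $V_{\kappa_v}\cap\bigcup_mD_\xi^m$.
\item If $s\in\partial D_\xi^n$, then $X(s,D_\xi^n)\cap V_{\kappa_v}$ belongs to a measure of $v$.
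\item If $s\in D_\xi$, then $g(s,\xi)<\kappa_v$.
\end{itemize}
Insert such a $v$ at the end of the stem of $p$. Given a further extension and $\xi<\zeta$, the first property lets us put the part before $v$ into some $D_\xi^m$. By the second, at most $m$ insertions before $v$, with suitably small sets, put it into $D_\xi$. The resulting condition forces $\dot f(\xi)<\kappa_v$. So $\dot f$ is forced to be bounded.
\end{proof}

\section{Trees after Radin forcing}

In this section we work in a model from Lemma~\ref{prepared}. If $u$ is a measure sequence on $\nu$ in $V^*$, it remains one in this model and $R(u)$ is unchanged, because no subsets of $\nu$ have been added.

Given an $R(u)$-name $\dot<$ for a tree order on an ordinal, write $x<_sy$ if some condition with stem $s$ forces $x\mathrel{\dot<}y$. Each $<_s$ is a tree order, and $t\sqsubseteq s$ implies ${<_s}\subseteq{<_t}$.

\subsection{The first successor}

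\begin{theorem}\label{singular}
Let $u$ be a short measure sequence on $\nu\in I$. Suppose {\rm(A)} and {\rm(B)} hold for $\chi=\nu$, as in Lemma~\ref{prepared}(b). Then $R(u)$ forces that there is no $\nu^+$-Suslin tree.
\end{theorem}

Put $\lambda=\nu^+$. Suppose that $\dot<$ names a tree order on $\lambda$ which $p^*$ forces to be Suslin. By pruning, we may assume that $p^*$ forces every node to have two incomparable extensions.

The orders $<_s$ may have branches, so (A) cannot be applied to them directly. We first select nodes that avoid those branches.

Let $\mathcal M=\bigcup_{n<\omega}\mathcal M_n$, where $\mathcal M_n\in\mathcal M_{n+1}$ are elementary submodels of a large $H(\Omega)$ of size $\nu$, with $V_\nu\cup\{u,R(u),\dot<\}\subseteq\mathcal M_0$. Say that $s$ \emph{catches} $x$ over $\mathcal M$ if $x$ lies on a branch of $<_s$ that belongs to $\mathcal M$. This property is $\sqsubseteq$-open in $s$, because a branch of $<_s$ generates a branch of $<_t$ when $t\sqsubseteq s$.

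\begin{lemma}\label{avoid}
There are $x\in\lambda\setminus\mathcal M$ and $p\le p^*$ such that no extension of $p$ has a stem that catches $x$ over $\mathcal M$.
\end{lemma}

\begin{proof}
Every bounded subset of $\lambda$ that belongs to $\mathcal M_n$ is contained in $\mathcal M_n$. Therefore:
\begin{quote}
$(\dagger)$ Two branches of the same $<_s$ that belong to $\mathcal M_n$ and share a point outside $\mathcal M_n$ are equal.
\end{quote}
Suppose the lemma fails. Fix $x_0\in\lambda\setminus\mathcal M$, and take $p\le p^*$ whose stem catches $x_0$ by a branch $b\in\mathcal M$. Choose $y_n\in(b\cap\mathcal M)\setminus\mathcal M_n$ for each $n$. Shrinking the final set of $p$, we may assume that $p\Vdash y_n\mathrel{\dot<}x_0$ for all $n$. Extend $p$ to force that two specific nodes $x,x'$ are incomparable extensions of $x_0$. Let
\[
D_x=\{s:s\text{ catches }x,\text{ and }y_n<_sx\text{ for all }n\}.
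\]
By our supposition, the conditions with stem in $D_x$ are dense below $p$.

We claim that $\partial D_x\subseteq D_x$. Suppose $X(s,D_x)\in U_i$. By Lemma~\ref{radin}(c), $y_n<_sx$ for all $n$. Let $E_{n,y}$ be the $\sqsubseteq$-open set of stems $t$ such that $y$ and $y_n$ lie on a common branch of $<_t$ belonging to $\mathcal M_n$. Since $D_x\subseteq\bigcup_nE_{n,x}$, we can fix $n$ with $X(s,E_{n,x})\in U_i$. Put
\[
c=\{y<\lambda:X(s,E_{n,y})\in U_i\}.
\]
As $u$ is short, $i\in\mathcal M$. Hence $c\in\mathcal M$. It contains $x\notin\mathcal M$, so it is unbounded.

Take $y<y'$ in $c$. For $U_i$-almost all $(v,q)$, intersecting two witnessing sets gives a stem $t=s^\frown(v,B,q)$ in $E_{n,y}\cap E_{n,y'}$. By $(\dagger)$, $y<_ty'$. Lemma~\ref{radin}(c) now gives $y<_sy'$. Thus $c$ generates a branch of $<_s$ that lies in $\mathcal M$ and contains $x$. This proves the claim.

By Lemma~\ref{radin}(b), $D_x$ is $\sqsubseteq$-dense below the stem of $p$. The same holds for $D_{x'}$. So some extension of $p$ has a stem $t\in D_x\cap D_{x'}$. The two catching branches belong to a common $\mathcal M_n$, and both contain $y_n$. By $(\dagger)$ they are equal. So $x$ and $x'$ are $<_t$-comparable, contrary to the choice of $p$.
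\end{proof}

\begin{proof}[Proof of Theorem~\ref{singular}]
By (B), there are at most $\lambda$ pairs $(s,b)$ in which $b$ is a branch of $<_s$. Apply Lemma~\ref{avoid} to models $\mathcal M^\alpha$, for $\alpha<\lambda$, chosen so that each such pair belongs to $\mathcal M^\alpha$ for all large $\alpha$. We obtain conditions $p_\alpha\le p^*$ and nodes $x_\alpha$, which we can make increasing. After thinning, $p_\alpha=(s_0,A_\alpha)$ for a fixed $s_0$. Say that a stem is \emph{allowed for $\alpha$} if it is the stem of an extension of $p_\alpha$. This property is $\sqsubseteq$-open.

For $\xi\in(I\cap\nu)\cup\{\omega\}$, let $\B_\xi$ be the set of stems with top $\xi$, ordered by $\sqsubseteq$. For $\xi=\omega$ this is $\mathbb Q(\omega,\nu)$. Otherwise it is a disjoint sum of fewer than $\nu$ posets $R(v)\times\mathbb Q(\xi,\nu)$ with $|R(v)|<\nu$. So $\B_\xi$ is $\nu$-cc, and Lemma~\ref{prepared}(b) permits its use in (A).

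Given a $\B_\xi$-generic $K$, put $x_\alpha\prec x_\beta$ if some $t\in K$ is allowed for both $\alpha$ and $\beta$ and satisfies $x_\alpha<_tx_\beta$. Leave all other nodes isolated. This is a tree order.

We check that it is forced to be branchless. Otherwise, since $|\B_\xi|\le\nu$, some $s\in\B_\xi$ forces an unbounded set $Y$ of nodes into a branch. By Lemma~\ref{radin}(d), $Y$ is a $<_s$-chain. Choose $x_\alpha\in Y$ with $\alpha$ so large that the branch of $<_s$ generated by $Y$ lies in $\mathcal M^\alpha$. Some $t\sqsubseteq s$ is allowed for $\alpha$. It catches $x_\alpha$ over $\mathcal M^\alpha$, a contradiction.

Let $\Delta_\xi$ be the tree graph of this name. Put $\Gamma_0=\Delta_{\tp(s_0)}$ and $\Gamma_\xi=\Delta_\xi$ for $\xi\in I\cap\nu$. Let the other $\Gamma_\xi$ be empty. Obtain $f$ and $E$ from (A), and fix an unbounded $J\subseteq\lambda$ such that $f(x_\alpha)$ is constant for $\alpha\in J$.

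For $x<y$, let $A_{xy}$ be the set given by Lemma~\ref{radin}(a) for $D=\{s:x<_sy\}$. Define
\[
A'_\beta=\{(v,q)\in A_\beta:\kappa_v\in E\text{ and }
\forall x<x_\beta\ (h(x,x_\beta)<\kappa_v\Rightarrow(v,q)\in A_{xx_\beta})\}.
\]
Since $h(\cdot,x_\beta)$ is injective, closure under diagonal intersections gives $A'_\beta\in F(u)$. Put $p'_\beta=(s_0,A'_\beta)$.

Let $\alpha<\beta$ be in $J$. Suppose that a common extension of $p'_\alpha$ and $p'_\beta$, with stem $t$, forces $x_\alpha\mathrel{\dot<}x_\beta$. Let
\[
s=t\,|\max\{\tp(s_0),h(x_\alpha,x_\beta)\}.
\]
Every deleted triple comes from $A_{x_\alpha x_\beta}$. So $x_\alpha<_sx_\beta$ by Lemma~\ref{radin}(a) and (c). By \eqref{cut}, $s$ is allowed for $\alpha$ and $\beta$. Hence $\{x_\alpha,x_\beta\}\in\Delta_{\tp(s)}$.

If $\tp(s)=\tp(s_0)$, this is an edge of $\Gamma_0$. Otherwise $\xi=\tp(s)$ belongs to $E$ and is at most $h(x_\alpha,x_\beta)$, and we have an edge of $\Gamma_\xi$. Both contradict (A).

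Thus $\{x_\alpha:\alpha\in J,\ p'_\alpha\in G\}$ is forced to be an antichain. By the $\lambda$-chain condition, some $p'_\alpha$ forces that it has size $\lambda$. This contradicts the choice of $p^*$.
\end{proof}

\subsection{The second successor}

\begin{proposition}\label{treeprop}
Suppose {\rm(C)} holds for $\chi$, with $\lambda=\chi^+$ and $\theta=\chi^{++}$. Let $R$ be a poset of size at most $\chi$, or let $R=R(u)$ with $\kappa_u=\chi$. Then $R$ forces the tree property at $\theta$.
\end{proposition}

\begin{proof}
If $|R|\le\chi$, regard each condition as its own stem. Let $\dot<$ name a tree of height $\theta$ with levels of size less than $\theta$, enumerated level by level with universe $\theta$. Apply (C) to the orders $<_s$. By the chain condition, we may shrink $S$ so that each $\delta\in S$ is forced to be the first node of level $\delta$. Its predecessors are then forced to be cofinal in $\delta$.

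We claim that, for $\delta,\delta'\in S$, densely many conditions have a stem $s$ for which $\pred_s(\delta)$ and $\pred_s(\delta')$ are cofinal in $\delta$ and $\delta'$ respectively. For $|R|\le\chi$ this follows from the pigeonhole principle, as both ordinals have cofinality $\lambda$.

Suppose $R=R(u)$, and fix $p$. For a cofinal set of $y<\delta$ of order type $\lambda$, choose $p_y\le p$ forcing $y\mathrel{\dot<}\delta$, all with the same stem. By the $\lambda$-cc, one of these conditions, say $p'$, forces that $p_y\in G$ for cofinally many $y$. Any $(s,A)\le p'$ is compatible with cofinally many $p_y$. Cut the common extensions at $\tp(s)$. By \eqref{cut} and the pigeonhole principle, some $t\sqsubseteq s$ has $\pred_t(\delta)$ cofinal in $\delta$. Now choose $p''\le p'$ with the corresponding property for $\delta'$. Two successive $\sqsubseteq$-extensions of its stem prove the claim.

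Choose $\alpha<\theta$ such that, for every $s$, distinct members of $\mathcal B_s$ have distinct intersections with $\alpha$. In the extension, some node $z$ of level $\alpha$ lies below $\theta$ many $\delta\in S$. It suffices to show that, for any two such $\delta<\delta'$, every predecessor of $\delta$ is a predecessor of $\delta'$. The union of these sets of predecessors is then a branch.

Otherwise, some condition forces that $z$ is below both $\delta$ and $\delta'$, and that a node $y$ is below $\delta$ but not below $\delta'$. Extend it to have a stem $s$ as in the claim. Then
\[
\pred_s(\delta)=b\cap\delta,\qquad \pred_s(\delta')=b'\cap\delta'
\]
for some $b,b'\in\mathcal B_s$. Both branches contain $z\ge\alpha$, so they agree below $\alpha$ and are equal. Hence $y<_s\delta'$. This is a contradiction, because conditions with the same stem are compatible.
\end{proof}

\section{Proof of the main theorem}

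Let $G$ be $R(u^*)$-generic over $V^*$. Let $C$ consist of $\omega$ and all $\kappa_v$ such that $v$ occurs in a triple of a condition in $G$. By insertion and by shrinking the sets in conditions, $C$ is a club in $\kappa$. Likewise, $\kappa_v$ is a limit point of $C$ exactly when $v$ has positive length.

Let $\nu<\eta$ be consecutive members of $C$. Choose a condition in $G$ in which they are consecutive and the set attached to $\eta$ is empty. Below it, the forcing is a product of cones in
\[
L\times\mathbb Q(\nu,\eta)\times R(\eta,u^*).
\]
The lower factor $L$ is as follows.
\begin{itemize}
\item If $\nu=\omega$, then $L$ is trivial.
\item If $\nu$ is the successor of $\xi$ in $C$, then $L$ is the poset $\B_\xi$ of stems from Section 6. It is $\nu$-cc, has size $\nu$, and is definable as in Lemma~\ref{prepared}(b).
\item If $\nu$ is a limit point of $C$, then $L=R(u)$ for a short $u$ on $\nu$. It is $\nu^+$-cc and has size at most $\nu^{++}$.
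\end{itemize}

By Lemma~\ref{radin}(e) and the closure of direct extensions, $R(\eta,u^*)$ adds no subsets of $\eta$ to $V^*$. The product of the first two factors has size $\eta$. So every subset of $\eta$ in $V^*[G]$ lies in the extension by $\mathbb Q(\nu,\eta)\times L$. We view this as an $L$-extension of the model in Lemma~\ref{prepared}. By the chain condition of $L$, the cardinals in $(\nu,\eta]$ are $\nu^+,\nu^{++},\nu^{+3}$ and $\nu^{+4}=\eta$ of that model. We consider them in turn.

\emph{At $\nu^+$.} If $\nu$ is a limit point of $C$, there is no Suslin tree by Theorem~\ref{singular}. If $\nu$ is a successor point, all Aronszajn trees are special by (A$'$) for $\chi=\nu$. If $\nu=\omega$, they are special by Lemma~\ref{prepared}(c).

\emph{At $\nu^{++}$.} The tree property holds by Proposition~\ref{treeprop} for $\chi=\nu$, or by Lemma~\ref{prepared}(c) if $\nu=\omega$.

\emph{At $\nu^{+3}$.} The poset $L\in V^*$ is $\nu^{++}$-cc and has size at most $\nu^{++}$. So all Aronszajn trees are special by (A$'$) for $\chi=\nu^{++}$.

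\emph{At $\nu^{+4}$.} The tree property holds by Proposition~\ref{treeprop} for $\chi=\nu^{++}$.

Before forcing with $L$, both $\chi=\nu$ and $\chi=\nu^{++}$ satisfy $\chi^{<\chi}=\chi$. By Specker's theorem there is a special $\chi^+$-Aronszajn tree in that model. It remains one, since $\chi^+$ is preserved.

The factorization also shows that $\kappa$ and all limit points of $C$ are strong limit cardinals in $V^*[G]$. They are the only uncountable limit cardinals up to $\kappa$. By Lemma~\ref{regular}, $\kappa$ is inaccessible. Let $\kappa^*\le\kappa$ be the least inaccessible cardinal of $V^*[G]$.

Then $(V^*[G])_{\kappa^*}$ is a model of ZFC whose uncountable limit cardinals are all singular. The members of $C$ in it are the cardinals $\aleph_{\delta+4n}$, where $\delta$ is zero or a limit ordinal. Every regular uncountable cardinal is therefore one of the four cardinals just considered, for some $\nu\in C$. This proves clauses (1)--(3) of Theorem~\ref{main}. A special tree is not Suslin, so the model satisfies GSH. \qed

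\end{document}
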